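# The conserved lattice gas has a phase transition below density 1/2 in every dimension d ≥ 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the conserved lattice gas, or facilitated exclusion process, on $\mathbb Z^d$, a particle with an occupied neighbour jumps to each empty neighbouring site at rate one. Frozen configurations exist at all densities up to $1/2$. In dimension one, the transition from freezing to sustained activity occurs exactly at $1/2$. For $d\ge2$, simulations have long indicated a transition strictly between $0$ and $1/2$. We prove both bounds. Started from a product measure, the process freezes at every density below $1/(2d)$, and it keeps a positive density of active particles forever at every density above $1/2-\varepsilon_d$, for some $\varepsilon_d>0$.

## 1. Introduction

For $\eta\in\{0,1\}^{\mathbb Z^d}$ and neighbours $x\sim y$, put
$$A_x=\eta(x)\,\mathbf 1\Big\{\sum_{z\sim x}\eta(z)\ge1\Big\},\qquad c_{xy}=A_x\,(1-\eta(y)).$$
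The site $x$ is *active* if $A_x=1$. Each directed edge $(x,y)$ carries a rate-one Poisson clock. When it rings and $c_{xy}=1$, the particle at $x$ jumps to $y$. This is the conserved lattice gas of Rossi, Pastor-Satorras and Vespignani [RPV], in the continuous-time form of [AGLS, ESS]. A configuration is *frozen* if it has no active site. The two checkerboards are frozen and have the largest possible density, $1/2$.

### Previous results

For $d=1$ this is the facilitated exclusion process, and the transition occurs at density $1/2$ [BESS, AGLS]. Blondel, Erignoux and Simon [BES] showed that the frozen and active phases evolve according to a Stefan problem. Sharp freezing times were obtained in [BEKL]. The one-dimensional theory relies on a mapping to a monotone zero-range process and on explicit invariant measures. Neither is available for $d\geq 2$.

For $d\ge2$, simulations indicate a critical density $\rho_c\in(0,1/2)$, close to $1/3$ when $d=2$ [RPV, ERSS, GLS]. Between $\rho_c$ and $1/2$, the dynamics should avoid the frozen configurations forever. Ayyer, Goldstein, Lebowitz and Speer [AGLS, §1] formulate this picture and note that they cannot prove freezing even for $\rho<10^{-23}$. Erignoux, Shapira and Simon [ESS, §1] wrote of the case $d\ge2$ in 2025 that "no theoretical result has been mathematically proved so far."

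The closest rigorous results concern other models.

* Kim, Lee and Seo [KLS] study a directional variant on the torus, in which the facilitating particle must lie directly behind the jumping one. They prove absorption at sufficiently small density, by confining particles to finite islands, and long transience for $\rho\in(1/2,3/4)$.
* For activated random walks and stochastic sandpiles, the critical density is known to be positive [RS, ST] and strictly below the maximal stable density [AFG, CFT]. Those proofs use the abelian property, which the conserved lattice gas lacks.

### The result

Let $\mathbb P_\rho$ be the law of the process $(\eta_t)$ started from the Bernoulli product measure of density $\rho$. The *odometer* is
$$u_t(x)=\int_0^tA_x(\eta_s)\,ds .$$

**Theorem.** *Let $d\ge2$.*

**(a)** *If $\rho<1/(2d)$, then $\mathbb E_\rho u_\infty(0)<\infty$. Almost surely every site changes its state finitely often, and the limiting configuration is frozen.*

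**(b)** *There is $\varepsilon_d>0$ such that, for all $\rho\in[0,1]$ and all $t\ge0$,*
$$\mathbb P_\rho\big(\eta_t(0)=\eta_t(e_1)=1\big)\ \ge\ \rho-\tfrac12+\varepsilon_d .$$
*If $\frac12-\varepsilon_d<\rho<1$, then almost surely every site changes its state infinitely often.*

Thus both phases exist, and every density at which the behaviour changes lies in $[\frac1{2d},\frac12-\varepsilon_d]$. In the plane the lower bound is $1/4$. We do not prove that there is only one such density, since no monotonicity in $\rho$ is known. The constant $\varepsilon_d$ given by the proof is very small.

### Method

We use the gradient identity
$$c_{xy}-c_{yx}=A_x-A_y, \tag{1.1}$$
which holds because $A_x\eta(y)=\eta(x)\eta(y)=A_y\eta(x)$.

Part (a) comes from an $H^{-1}$ energy computation, a device familiar from hydrodynamic limits.

For (b), a frozen state of density close to $1/2$ consists mostly of large perfect checkerboards, and we show that the dynamics cannot build these. The central step is that activity cannot cross part of a checkerboard and leave it intact (Section 4). On the other hand, repairing a defect can send activity into the neighbouring checkerboard (Section 5). Together these facts make it very unlikely that a box crystallizes (Section 6). A multiscale induction of a standard kind (compare [ST]) makes this estimate uniform in time (Section 7).

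### Notation and standard facts

Write $B_r(z)=z+[-r,r]^d\cap\mathbb Z^d$ and $B_r=B_r(0)$. The norm $|\cdot|$ is Euclidean, $\langle f,h\rangle=\sum_xf(x)h(x)$, and $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$. Unless stated otherwise, $c,C>0$ depend only on $d$. A site is *touched* in a time interval if a jump starts or ends there during that interval.

We use the following facts from [LL, Chapters 4 and 6]. There is a function $g$, with the symmetries of the lattice, such that $-\Delta g=\delta_0$ and
$$g(y)=\begin{cases}-\frac1{2\pi}\log|y|+\text{const}+O(|y|^{-2}),&d=2,\\ C_d|y|^{2-d}+O(|y|^{-d}),&d\ge3.\end{cases}\tag{1.2}$$
For $x\in D\subset B_R$, the Dirichlet Green function satisfies $-\Delta G_D(x,\cdot)=\delta_x-\omega_x$, where $\omega_x$ is the exit distribution of simple random walk from $D$. For $R\geq 2$ we have $G_D\le C\log R$ and $\sum_yG_D(x,y)\le CR^2$. If $D=B_{2L}$, Harnack's inequality gives $\omega_x\le C_0\,\omega_y$ for $x,y\in B_L$.

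We also use a weak form of the isoperimetric inequality in a cube $\Lambda$ [BL]:

**(I)** If $S\subset\Lambda$, at least $c\min(|S|,|\Lambda\setminus S|)^{1/2}$ points of $S$ have a neighbour in $\Lambda\setminus S$.

## 2. Freezing below density 1/(2d)

The process is a translation-equivariant function of i.i.d. variables, so it is ergodic under translations. By (1.1), $\mathbb E_\rho\eta_t(0)=\rho$. We drop the subscript $\rho$ in this section.

**Lemma 2.1.** *For all $t$, $\ \mathbb E[\eta_0(0)u_t(0)]\ge\frac1{2d}\mathbb E u_t(0)$.*

*Proof.* For $\mu>0$ let $g_\mu=(\mu-\Delta)^{-1}\delta_0$. This kernel is positive, summable and positive definite, and
$$2d\,(g_\mu(0)-g_\mu(e_1))=1-\mu g_\mu(0)\le1.$$
Put $q_t=\eta_t-\eta_0$ and $V(t)=\mathbb E[q_t(0)\,(g_\mu*q_t)(0)]$. Then $V\ge0$ and $V(0)=0$.

By (1.1), the drift of $q_t$ is $\Delta A$. A jump $x\to y$ adds $\delta_y-\delta_x$ to $q_t$. Translation invariance therefore gives
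$$V'(t)=2\,\mathbb E\big[A_0\,(\Delta g_\mu*q_t)(0)\big]+2\big(g_\mu(0)-g_\mu(e_1)\big)\,\mathbb E\sum_{y\sim0}c_{0y}.$$
We have $\Delta g_\mu=\mu g_\mu-\delta_0$ and $A_0q_t(0)=A_0(1-\eta_0(0))$. An active site has an occupied neighbour, so $\sum_yc_{0y}\le(2d-1)A_0$. Hence
$$V'(t)\le2\,\mathbb E\big|(\mu g_\mu*q_t)(0)\big|+2\,\mathbb E[A_0\,\eta_0(0)]-\tfrac1d\,\mathbb EA_0 .$$
The field $q_t$ is centred and ergodic, so its spectral measure has no atom at $0$. The Fourier transform of $\mu g_\mu$ is bounded by $1$ and tends to $0$ away from the origin as $\mu\to0$. So the first term tends to $0$, boundedly in $t$. Integrate in time and let $\mu\to0$. ∎

**Lemma 2.2.** *If $\rho'>\rho$, then $\sup_t\mathbb E[(\eta_0(0)-\rho')\,u_t(0)]<\infty$.*

*Proof.* Let $f=\eta_0-\rho'$, and let $\Pi=I+\Delta/(2d)$ be the kernel of a simple random walk $X$ independent of $\eta_0$. Define $w_0=0$ and $w_{n+1}=(f+\Pi w_n)_+$. The increasing limit $w$ is the odometer of a divisible sandpile (compare [BPS]).

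With $S_k=\sum_{i<k}f(X_i)$, induction gives $w_n(x)\le E_x\max_{0\le k\le n}S_k$. Averaging over both $X$ and $\eta_0$,
$$\mathbb Ew(0)\le\sum_n n\,P(S_n>0).$$
Let $\ell_n$ be the largest number of visits to one site in the first $n$ steps. Given the walk, Hoeffding's inequality bounds the probability of $S_n>0$ by $\exp(-2(\rho'-\rho)^2n/\ell_n)$. The walk avoids its starting point for $n$ steps with probability at least $cn^{-1/2}$, so $P(\ell_n>n^{2/3})\le Cne^{-cn^{1/6}}$. Thus $\mathbb Ew(0)<\infty$, and $f\le w-\Pi w$.

Let $v(x)=\mathbb E[u_t(x)\mid\eta_0]$. By (1.1), $\Delta v=\mathbb E[\eta_t\mid\eta_0]-\eta_0$, so $|\Delta v|\le1$. Since $0\le v\le t$, stationarity gives
$$\mathbb E[f(0)v(0)]\le\mathbb E[(w-\Pi w)(0)\,v(0)]=\mathbb E[w(0)\,(v-\Pi v)(0)]\le\tfrac1{2d}\mathbb Ew(0).\qquad∎$$

*Proof of Theorem (a).* Choose $\rho<\rho'<1/(2d)$. The two lemmas show that $(\frac1{2d}-\rho')\,\mathbb Eu_t(0)$ is bounded in $t$. The expected number of jumps from a site is at most $2d\,\mathbb Eu_\infty(0)<\infty$, so $\eta_t$ converges. An active site in the limit would have infinite odometer, so the limit is frozen. ∎

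## 3. Estimates that are uniform in the exterior

Without monotonicity there is no worst boundary condition. We therefore prove estimates that hold whatever the clocks outside a box do.

A *law* consists of a deterministic initial configuration and a distribution of the clocks with these properties: only finitely many clocks ever ring, no two ring together, and their predictable intensities in their joint natural filtration are uniformly bounded. A law is *fair in $D$* if every directed edge meeting $D$ has intensity $1$. Let
$$\overline P_D(E)=\sup\{P(E):P\text{ is a law that is fair in }D\}.$$
This quantity decreases when $D$ grows.

Given the past at a finite stopping time, the shifted process again has a law that is fair in $D$. We call this *restarting*.

The events below have the form "at some time $\tau$, the trajectory up to $\tau$ has a certain property". Such events are increasing unions of events with bounded time horizon. They satisfy a product inequality.

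**Lemma 3.1.** *Let $D_1,\dots,D_k\subset D$, and suppose no edge meets two of the $D_i$. Then*
$$\overline P_D\Big(\bigcap_iE_i\Big)\le\prod_i\overline P_{D_i}(E_i).$$

*Proof.* We may assume that the events are determined by time $T$. Let $P$ be fair in $D$, with intensities $\gamma_e$, and suppose $E=\bigcap_i E_i$ has $P(E)>0$. Define
$$dQ=\frac{\mathbf 1_E+\epsilon}{P(E)+\epsilon}\,dP.$$
By martingale representation and Girsanov's theorem for point processes [Br, Chapters III and VI], the intensities under $Q$ are $\gamma_e\beta_e$ with $\beta_e$ predictable. Each $\beta_e$ is bounded above and away from $0$, because the density is. The relative entropy is
$$\operatorname{Ent}(Q|P)=\sum_eI_e,\qquad I_e=E_Q\int_0^T\gamma_e(\beta_e\log\beta_e-\beta_e+1)\,dt\ge0 .$$

Let $P_i$ have intensity $1$ on the edges meeting $D_i$ and $\gamma_e\beta_e$ on the others. Then $P_i$ is fair in $D_i$, and $\operatorname{Ent}(Q|P_i)$ is the sum of $I_e$ over the edges meeting $D_i$. Hence
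$$\sum_i\operatorname{Ent}(Q|P_i)\le\operatorname{Ent}(Q|P)\le\log\frac{1+\epsilon}{P(E)}.$$
With $\mathsf h$ the binary entropy function, we also have
$$\operatorname{Ent}(Q|P_i)\ge Q(E_i)\log\big(1/\overline P_{D_i}(E_i)\big)-\mathsf h(Q(E_i)).$$
Let $\epsilon\to0$, so that $Q(E_i)\to1$. ∎

Under a law that is fair in $D$, and for $f$ supported in $D$, (1.1) shows that
$$M_t(f)=\langle f,\eta_t-\eta_0\rangle-\langle\Delta f,u_t\rangle \tag{3.1}$$
is a martingale. It is the compensated sum of the increments $f(y')-f(y)$ over the jumps $y\to y'$.

The next lemma is a Harnack inequality for the odometer.

**Lemma 3.2.** *Let $\mu,\nu$ be probability measures on $B_L$. Put $G=G_{B_{2L}}$ and $\Gamma=\max(\|G\mu\|_\infty,\|G\nu\|_\infty)$, and let $s>0$. Under any law that is fair in $B_{2L}$, with probability at least $1-e^{-cs/\Gamma}$,*
$$\langle\mu,u_t\rangle\le C\langle\nu,u_t\rangle+s+CL^2\,\mathbf 1\{\eta_t\ne\eta_0\text{ somewhere in }B_{2L}\}\quad\text{for all }t.$$

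*Proof.* Let $\theta=1/(2C_0\Gamma)$ and $H=1+\theta(G\mu-C_0G\nu)$. Then $H\in[\frac12,\frac32]$, and $H=1$ outside $B_{2L}$. Harnack's inequality gives $-\Delta H\ge\theta(\mu-C_0\nu)$ on all of $\mathbb Z^d$.

As in Liggett's comparison of exclusion with independent walks [Li, Chapter VIII],
$$\sum_{(x,y)}c_{xy}\Big(\frac{H(y)}{H(x)}-1\Big)=\sum_xA_x\frac{\Delta H(x)}{H(x)}-\sum_{\{x,y\}}\eta(x)\eta(y)\frac{(H(x)-H(y))^2}{H(x)H(y)},$$
where $(x,y)$ runs over directed edges and $\{x,y\}$ over undirected ones. The last sum is nonnegative, so
$$\exp\big(\langle\log H,\eta_t-\eta_0\rangle-\langle\Delta H/H,u_t\rangle\big)$$
is a positive supermartingale. With probability at least $1-e^{-2\theta s/3}$ it stays below $e^{2\theta s/3}$. To finish, use $-\Delta H/H\ge\theta(\frac23\mu-2C_0\nu)$ and $\sum|\log H|\le C\theta L^2$. ∎

Take point masses and $s=L^2$. For large $L$, with probability at least $1-e^{-L}$,
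$$u_t(x)\le C\,(u_t(y)+L^2)\qquad\text{for all }x,y\in B_L,\ t\ge0. \tag{3.2}$$
The same proof gives (3.2) for the infinite-volume process.

## 4. Activity cannot cross a checkerboard and leave it intact

Fix one of the two checkerboards $\xi$. Call $x$ *black* if $\xi(x)=1$ and *white* otherwise. A set is *clean* when the configuration agrees with $\xi$ on it.

Let $F_b$ be the event that there is a time $\tau$ such that:

* $B_{20b}$ is clean at times $0$ and $\tau$;
* during $[0,\tau]$, some site of $B_{4b}$ is touched, but no site of $B_b$ is.

Write $F_b(z)$ for the same event centred at $z$. Let $p(b)$ be the larger of the values of $\overline P_{B_{20b}}(F_b)$ for the two checkerboards.

**Proposition 4.1.** *$p(b)\to0$ as $b\to\infty$.*

The idea is as follows. A vacated black site is refilled after an exponentially distributed amount of neighbouring activity. Among $N$ vacancies, some therefore need almost $\log N$ units. If the box starts and ends clean, this activity is approximately equal to a Green function martingale that does not see the refilling jumps. So typical vacated sites must receive as much activity as the exceptional ones. A second moment computation shows that this is too much.

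*Proof.* Put $\lambda=\log b$. All estimates are uniform over laws that are fair in $B_{20b}$.

**Step 1: choice of a scale.** Suppose $B_{20b}$ is clean at time $0$. Just before a jump from $y\in B_{19b}$, both $y$ and one of its neighbours are occupied. The white one of these two sites was initially empty. So an earlier jump started within distance $2$ of $y$. Going backwards in time, we find on $F_b$:

**(C)** The starting points of the jumps in $[0,\tau]$ contain a chain, with steps of length at most $2$, from $B_{4b+1}$ to the complement of $B_{19b}$.

Let $J(R)$ be the number of jumps in $[0,\tau]$ that start in $B_R$. By (C), $J(5b)\ge b/3$.

On $F_b$ we have $u_\tau=0$ on $B_{b-1}$. Apply Lemma 3.2 with $L=10b$, with $\nu$ uniform on $B_{b-1}$, and with $\mu$ either uniform on $B_{10b}$ or a point mass. In these two cases $\Gamma\le Cb^{2-d}$ and $\Gamma\le C\lambda$ respectively. Outside an event of probability $o(1)$, every $\tau$ as in the definition of $F_b$ then satisfies the first two bounds in
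$$\sum_{B_{10b}}u_\tau\le b^2\log\lambda,\qquad\max_{B_{10b}}u_\tau<\lambda^3,\qquad J(9b)\le b^2\lambda. \tag{4.1}$$
The third also holds outside an event of probability $o(1)$. Indeed, the expected number of jumps from $B_{9b}$ before $\sum_{B_{10b}}u$ exceeds $b^2\log\lambda$ is at most $2d\,b^2\log\lambda$.

Define
$$N_j=2^{-j}b^2\lambda,\qquad r_j=\big\lfloor\min(b\lambda^{-1/8},\sqrt{N_j}\,\lambda^2)\big\rfloor,\qquad R_0=9b,\qquad R_{j+1}=R_j-4r_j .$$
Then $\sum_jr_j=O(b\lambda^{-1/8}\log\lambda)=o(b)$, so $R_j\ge5b$ for all $j$. Since $J(R_0)\le N_0$ and $J(5b)\ge b/3$, there is a $j$ with $N_j\ge b/3$ such that $(N,r,R)=(N_j,r_j,R_j)$ satisfies
$$J(R)\le N,\qquad J(R-4r)>N/2. \tag{4.2}$$

There are $O(\lambda)$ possible values of $j$. Fix one, and note that $\log N\asymp\lambda$. Let $F'$ be the event that $F_b$ occurs with a time $\tau$ satisfying (4.1) and (4.2). Call an event *negligible* if its probability is $o(1/\lambda)$. It suffices to show that $F'$ is negligible.

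Let $T$ be the first time at which $\max_{B_{10b}}u$ reaches $\lambda^3$ or more than $N$ jumps have started in $B_R$. On $F'$ we have $\tau<T$. All processes below are stopped at $T$.

Let $\chi:\mathbb Z^d\to[0,1]$ be $1/r$-Lipschitz, equal to $1$ on $B_{R-3r}$ and to $0$ outside $B_{R-2r}$. From now on, $x$ ranges over the black sites of $B_{R-2r}$.

**Step 2: the test function.** If $d=2$, choose the constant in (1.2) so that $g(y)=\frac1{2\pi}\log(r/|y|)+O(|y|^{-2})$. Let $\zeta$ be a fixed smooth function on $\mathbb R^d$, equal to $1$ for $|z|\le\frac14$ and to $0$ for $|z|\ge\frac12$. Put
$$\psi=2d\,\zeta(\cdot/r)\,g-\delta_0 .$$
Since $2d(g(0)-g(e_1))=1$,
$$\psi(y)=\psi(0)\quad\text{for }y\sim0. \tag{4.3}$$
By (1.2), $|\psi(y')-\psi(y)|\le C(1+|y|)^{1-d}$ for $y'\sim y$. The squared increments of $\psi$ over all edges thus sum to at most $C\lambda$. Also
$$-\Delta\psi=\mathbf 1_{\{y:\,y\sim0\}}+\kappa,\qquad|\kappa|\le Cr^{-d}\,\mathbf 1_{B_r}.$$

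Let $M^x=M(\psi(\cdot-x))$, as in (3.1). On $F'$, a site of $B_{R-r}$ with $u_\tau>0$ is touched or has a touched neighbour. Hence
$$\sum_{B_{R-r}}u_\tau\le\min(b^2\log\lambda,\,CN\lambda^3).$$
Since $\eta_\tau=\eta_0$ on $B_{20b}$, formula (3.1) and the choice of $r$ give
$$\Big|M^x_\tau-\sum_{y\sim x}u_\tau(y)\Big|\le\sqrt\lambda\qquad\text{on }F'. \tag{4.4}$$

The martingale $M^x$ has bounded jumps and predictable quadratic variation at most $C\lambda^4$. By Bernstein's inequality for martingales, $P(\sup_t|M^x_t|\ge\lambda^4)\le2e^{-c\lambda^4}$. We may therefore also stop when some $|M^x|$ reaches $\lambda^4$. Outside a negligible event, we still have $\tau<T$ on $F'$.

**Step 3: a lower bound on $\sum_x\chi(x)(M^x_\tau)^2$.** Each jump out of a black site of $B_{R-2r}$ creates a *vacancy*. Number the vacancies in order of creation, and let $x_i$ be the site of the $i$-th. There are at most $N+1$ of them.

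The *age* $a_i(t)$ is the integral of $\sum_{y\sim x_i}A_y$ over the part of $[0,t]$ during which vacancy $i$ exists. The vacancy is filled at rate exactly $a_i'(t)$. In particular, once created, it reaches age $a$ with probability at most $e^{-a}$. For bounded $h$, it follows that
$$W_i^h(t)=\int_0^{a_i(t)}h(a)\,da-h(a_i(t))\,\mathbf 1\{i\text{ is filled by time }t\}$$
is a martingale with second moment at most $\int_0^\infty h(a)^2e^{-a}da$. Martingales belonging to different vacancies have no common jumps, so they are orthogonal.

Put $s=0.9\log N$, $h_1(a)=e^a\mathbf 1\{a<s\}$ and $h_2=1$. Both second moments are at most $N^{0.9}$. For a filled vacancy,
$$W_i^{h_1}=e^s\mathbf 1\{a_i\ge s\}-1,\qquad W_i^{h_2}=a_i-1 .$$

On $F'$, every vacancy created by time $\tau$ has been filled by then. Let $n=\sum_i\chi(x_i)$, summed over these vacancies. Each jump has exactly one black endpoint, and at each site arrivals and departures balance by time $\tau$. Thus
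$$2n=\sum_{\text{jumps in }[0,\tau]}\chi(\text{black endpoint}),\qquad N/4\le n\le N, \tag{4.5}$$
where the bounds come from (4.2). By Doob's inequality, outside an event of probability $C\lambda^2N^{-0.1}$, at time $\tau$ we have
$$\sum_i\chi(x_i)\,e^s\mathbf 1\{a_i\ge s\}\ge n-N/\lambda,\qquad\sum_i\chi(x_i)\,a_i\le n+N/\lambda. \tag{4.6}$$

Now let $W^x=\sum_{i:\,x_i=x}(W_i^{h_1}-W_i^{h_2})$. These martingales are orthogonal, and $\sum_xE\sup_t(W^x_t)^2\le CN^{1.9}$.

The process $W^x$ jumps only when $x$ is refilled. By (4.3), such a jump does not change $M^x$. Hence
$$S:=\sum_x\chi(x)W^xM^x=\sum_x\chi(x)\int M^x_-\,dW^x+\sum_x\chi(x)\int W^x_-\,dM^x$$
is a martingale. The first sum on the right has second moment at most $C\lambda^8N^{1.9}$. The second has predictable quadratic variation
$$\sum_{(y,y')}\int_0^T c_{yy'}\Big(\sum_x\chi(x)W^x_t\,[\psi(y'-x)-\psi(y-x)]\Big)^2dt .$$
For each contributing edge, $\int_0^Tc_{yy'}dt\le\lambda^3$, and the inner sum is a martingale. Doob's inequality and orthogonality bound the expectation of the whole expression by $C\lambda^3\cdot\lambda\cdot N^{1.9}$. Therefore $\sup_t|S_t|\le N$ outside a negligible event.

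At time $\tau$, put $Y_x=\sum_{i:\,x_i=x}a_i$. Vacancies at one site exist at disjoint times, so (4.4) gives $Y_x\le M^x_\tau+\sqrt\lambda$. In particular, $a_i\ge s$ implies $M^{x_i}_\tau\ge s-\sqrt\lambda$. By (4.6),
$$\sum_x\chi(x)Y_xM^x_\tau=\sum_i\chi(x_i)e^s\mathbf 1\{a_i\ge s\}M_\tau^{x_i}-S_\tau\ \ge\ (s-\sqrt\lambda)(n-N/\lambda)-N .$$
If $0\le Y\le M+\sqrt\lambda$, then $YM\le M^2+\sqrt\lambda\,Y$. Using (4.5) and (4.6) again, we conclude that on $F'$, outside a negligible event,
$$\sum_x\chi(x)(M^x_\tau)^2\ge(0.9-o(1))\,n\log N. \tag{4.7}$$

**Step 4: an upper bound.** Regard $\mathbf M=(M^x)_x$ as a martingale in the Hilbert space with norm $\|v\|^2=\sum_x\chi(x)v_x^2$. A jump $y\to y'$ changes $\mathbf M$ by the vector $(\psi(y'-x)-\psi(y-x))_x$. At most $N+1$ jumps contribute.

Write $[\mathbf Z]$ for the sum of the squared norms of the jumps of a purely discontinuous martingale $\mathbf Z$. The Burkholder–Davis–Gundy inequality in Hilbert space states that
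$$E\sup_t\|\mathbf Z_t\|^4\le C\,E\big([\mathbf Z]_\infty^2\big), \tag{4.8}$$
with a universal constant.

If $d\ge3$, each jump has norm at most $C$. By (4.8), $\sup_t\|\mathbf M_t\|^2\le N\lambda^{3/4}$ outside an event of probability $C\lambda^{-3/2}$. This contradicts (4.7), so $F'$ is negligible.

Now let $d=2$, and put $\ell=\sqrt N\lambda^{-5}$. Then $\ell=o(r)$ and $r/\ell\le\lambda^7$. Split each jump vector into its coordinates with $|x-y|\le\ell$ and the rest. Taking compensated sums gives $\mathbf M=\mathbf M'+\mathbf M''$.

The jumps of $\mathbf M''$ have squared norm at most $C\log\lambda$. By (4.8), $\sup_t\|\mathbf M''_t\|^2\le N\lambda^{3/4}$ outside a negligible event.

For $y'=y+e$ and $1\le|y-x|\le\ell$, (1.2) gives
$$\psi(y'-x)-\psi(y-x)=-\frac2\pi\,\frac{(y-x)\cdot e}{|y-x|^2}+O(|y-x|^{-2}).$$
Black sites have density $1/2$, so the sum of the squares over these $x$ is at most
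$$\frac12\cdot\frac4{\pi^2}\cdot\pi\log\ell+C\le\frac1\pi\log N+C .$$
Let $z$ be the black endpoint of the jump. Since $\chi(x)\le\chi(z)+|x-z|/r$, the jump of $\mathbf M'$ has squared norm at most $\frac1\pi\chi(z)\log N+C$. By (4.5), on $F'$,
$$[\mathbf M']_\tau\le\frac2\pi\,n\log N+CN.$$

Finally, $\|\mathbf M'\|^2-[\mathbf M']=2\int\langle\mathbf M'_-,d\mathbf M'\rangle$ is a martingale. Apply Cauchy–Schwarz to the coordinates with $|x-y|\le\ell$, and use $\int_0^Tc_{yy'}dt\le\lambda^3$. This bounds its predictable quadratic variation by
$$C\lambda\cdot\lambda^3\ell^2\sum_x\chi(x)\sup_t(M'^{\,x}_t)^2 .$$
By Doob's inequality, the last sum has expectation at most $4E[\mathbf M']_\infty\le CN\lambda$. The martingale thus has second moment at most $CN^2\lambda^{-5}$, and it stays below $N$ outside a negligible event.

Combining these bounds, on $F'$ and outside a negligible event,
$$\|\mathbf M_\tau\|^2\le\Big(\frac2\pi+o(1)\Big)\,n\log N .$$
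Since $2/\pi<0.9$, this contradicts (4.7). So $F'$ is negligible. ∎

**Corollary 4.2.** *There are integers $b_0,K\geq 2$ such that $p(K^kb_0)\le\exp(-2^k)$ for all $k\ge0$.*

*Proof.* Consider the blocks $B_b(z)\subset B_{10Kb}$ with $z\in(2b+1)\mathbb Z^d$. On $F_{Kb}$, at least $cK$ of them are untouched, namely those inside $B_{Kb}$. By (C), at least $cK$ contain a touched site. By (I), at least $c\sqrt K$ untouched blocks $B_b(z)$ are adjacent to a block containing a touched site. For each of these, $F_b(z)$ occurs.

Fix $K$ so large that three such centres are always at mutual sup-distance greater than $50b$. Lemma 3.1 and a union bound give $p(Kb)\le C_K\,p(b)^3$ for all $b$. By Proposition 4.1, choose $b_0$ with $p(b_0)\le\min(1/C_K,1/e)$. Then $p(K^{k+1}b_0)\le p(K^kb_0)^2$ by induction. ∎

## 5. Repairing a defect sends activity into the checkerboard

**Lemma 5.1.** *Let $m$ be large. Suppose that at time $0$ the box $B_m$ is clean and $B_{m+1}$ is not. Let $E$ be the event that $B_{2dm}$ is clean at some time $\tau$ and no site of $B_1$ is touched in $[0,\tau]$. Under any law that is fair in $B_{2dm}$,*
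$$P(E)\le1-cm^{-d-1}.$$

*Proof.* Let $w$ be a site of minimal Euclidean norm with $\eta_0(w)\ne\xi(w)$. We first find a black site $x$, with $|x|<|w|$ and $|x-w|\le2$, such that
$$P\big(w\text{ is touched before }u(x)\text{ reaches }1\big)\le1-c_1, \tag{5.1}$$
where $c_1>0$ depends only on $d$. Any such $x$ is initially occupied.

If $w$ is white, it is occupied. Take for $x$ a neighbour of $w$ closer to the origin. Then $x$ is active, and with probability at least $c$ no clock meeting $\{x,w\}$ rings during $[0,1]$. This gives (5.1).

If $w$ is black, it is empty. Choose $x$ with $|x|<|w|$ and $w=x+e+e'$, where $e,e'$ are perpendicular unit vectors. Let $\mathcal N$ be the set of black sites within graph distance $2$ of $x$. Every neighbour $y$ of $w$ has a neighbour $\phi(y)\in\mathcal N\setminus\{w\}$: take $\phi(y)=y-e'$, except that $\phi(w+e')=x+2e'$.

Let $\sigma$ be the first time at which $w$ is touched or some site of $\mathcal N$ is active. Before $\sigma$, if $y$ is occupied then $\phi(y)$ is empty. So the jumps $y\to w$ and $y\to\phi(y)$ have the same rate. No particle leaves $\mathcal N$ up to time $\sigma$, so a jump of the second kind occurs at most once for each of the $2d$ sites $y$. Hence, with probability at least $2^{-2d}$, no jump of the first kind occurs up to time $\sigma$.

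On this event, either $\sigma=\infty$ and $w$ is never touched, or at time $\sigma$ the site $w$ is empty, $x$ is occupied and some $x'\in\mathcal N$ is active. If $x$ is not already active, the particle at $x'$ can jump to a common neighbour of $x$ and $x'$, which activates $x$. With conditional probability at least $c$, this jump (if needed) occurs in $(\sigma,\sigma+1]$, and there is no other ring on the edges meeting $B_3(x)$ in $(\sigma,\sigma+2]$. This proves (5.1).

Now let $D=\{z:|z|<|x|\}$, which is initially clean, and let $h=G_D(0,\cdot)$. The site $x$ has a neighbour $z$ with $|z|\le|x|-c$. By (1.2),
$$\omega_0(x)\ge h(z)\ge g(z)-\max_{|y|\ge|x|}g(y)\ge cm^{1-d}.$$
Let $T$ be the first time at which $B_{2dm}$ is clean or $B_1$ is touched. Then $u_T(0)=0$, so (3.1) gives
$$E_P\langle h,\eta_{t\wedge T}-\eta_0\rangle\ge\omega_0(x)\,E_P\,u_{t\wedge T}(x).$$
The variable on the left is bounded by $Cm^2$, and on $E$ it vanishes for large $t$. By (5.1), $P(u_T(x)\ge1)\ge c_1-P(E^c)$. Letting $t\to\infty$,
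$$Cm^2P(E^c)\ge cm^{1-d}\,(c_1-P(E^c)),$$
which proves the lemma. ∎

## 6. A box is unlikely to crystallize

Given $L$, call a site $z$ *crystallized at time $t$* if $\eta_t$ agrees with one of the two checkerboards on $B_{2L}(z)$ and at least $\sqrt L$ sites of $B_L(z)$ are touched in $[0,t]$.

**Proposition 6.1.** *For large $L$,*
$$\overline P_{B_{4L}}\big(\exists\,\tau:\ u_\tau(0)\le L^4\text{ and }0\text{ is crystallized at time }\tau\big)\le e^{-\frac12\log^2L}.$$

*Proof.* Let $n=\lceil\sqrt L\rceil$. By Corollary 4.2, there is $m=m(L)\to\infty$ with $m\le\log^CL$ and $p(m)\le e^{-\log^2L}$.

*Reduction to the final stage.* By (3.2), we may assume $u_\tau\le CL^4$ on $B_{2L}$. The number of jumps touching $B_L$ then has compensator at most $CL^{d+4}$ at time $\tau$. By the Poisson tail bound, we may assume there are at most $L^{d+5}$ such jumps. The two discarded events have total probability at most $2e^{-L}$.

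Let $\sigma_1<\sigma_2<\cdots$ be the times of the jumps touching $B_L$, and let $\sigma_0=0$. Consider the number of sites of $B_L$ touched in $(\sigma_i,\tau]$. It is at least $n$ for $i=0$, it drops by at most $2$ at each step, and it ends at $0$. So it equals $n$ or $n+1$ for some $i\le L^{d+5}$.

Restart at $\sigma_i$, and take a union bound over $i$ and the two checkerboards. It remains to prove
$$\overline P_{B_{4L}}(E_0)\le CL^de^{-\log^2L}, \tag{6.1}$$
where $E_0$ is the event that, for some $\tau$, the box $B_{2L}$ is clean at time $\tau$ and exactly $n$ or $n+1$ sites of $B_L$ are touched in $[0,\tau]$.

*A clean component stays untouched.* Let
$$\mathcal C=\{z\in B_L:\ B_{20m}(z)\text{ is clean at time }0\}.$$
This set is deterministic. At a cost $CL^dp(m)$, discard the events $F_m(z)$ for $z\in B_L$.

On $E_0$, the box $B_L$ contains an untouched cube of side at least $cL^{3/4}$. This cube is clean at time $\tau$, hence at time $0$. So some connected component $\Omega$ of $\mathcal C$ has $|\Omega|\ge n$ and contains a site $z$ with $B_m(z)$ untouched.

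If $z\in\Omega$ and $B_m(z)$ is untouched, then $B_{4m}(z)$ is untouched, because $F_m(z)$ fails. By connectedness, $B_m(z)$ is untouched for every $z\in\Omega$. In particular $|B_L\setminus\Omega|\ge n$.

*This is unlikely.* Fix a component $\Omega$ with $\min(|\Omega|,|B_L\setminus\Omega|)\ge n$. By (I), at least $cL^{1/4}$ sites $z\in\Omega$ have a neighbour in $B_L\setminus\mathcal C$. For each of them, $B_{20m}(z)$ is initially clean and $B_{20m+1}(z)$ is not. Choose $cL^{1/4}m^{-d}$ of these sites at mutual sup-distance greater than $100dm$.

If $\Omega$ is the component found above, the event of Lemma 5.1, with $20m$ in place of $m$, occurs around each chosen site. By Lemma 3.1, this has probability at most $\exp(-cL^{1/4}m^{-2d-1})$. Summing over the components proves (6.1). ∎

## 7. Proof of Theorem (b)

Fix $L$ large, depending only on $d$. Put
$$\ell_0=L,\qquad\ell_{k+1}=\ell_k^2,\qquad\epsilon_k=\sum_{i<k}\ell_i^{-1}\le2/L,\qquad Q_k(z)=z+\{0,\dots,\ell_k-1\}^d.$$
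Call $Q_k(z)$ *bad at time $t$* if the proportion of its sites that are crystallized at time $t$ exceeds $\epsilon_k$. Let $E_k(z,v)$ be the event that $Q_k(z)$ is bad at some time $t$ with $u_t(z)\le v$. Define
$$p_k=\overline P_{B_{10\ell_k}}\big(E_k(0,2\ell_k^3)\big).$$

**Lemma 7.1.** *With $\alpha=3d+13$, we have $p_k\le\ell_k^{-\alpha}$ for all $k$.*

*Proof.* By (3.2) and Proposition 6.1, $p_0\le e^{-L}+L^de^{-\frac12\log^2L}\le L^{-\alpha}$.

Assume the bound for $k$, and write $\ell=\ell_k$. We first show that
$$\overline P_{B_{10\ell}}\big(E_k(0,\ell^7)\big)\le\ell^4(p_k+e^{-\ell}). \tag{7.1}$$
Times with $u_t(0)\le2\ell^3$ contribute $p_k$. Suppose instead that $Q_k(0)$ is bad at a time $t$ with $u_t(0)\in[j\ell^3,(j+1)\ell^3]$, where $2\le j<\ell^4$. Restart when $u(0)$ reaches $(j-1)\ell^3$.

Between the restart and $t$, the odometer at $0$ increases by an amount in $[\ell^3,2\ell^3]$. By (3.2), outside an event of probability $e^{-\ell}$, it increases at every site of $B_{2\ell}$.

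Let $z\in Q_k(0)$ be crystallized at time $t$. Every site of $B_{L-1}(z)$ has been active since the restart and is inactive at time $t$. So that site or one of its neighbours has been touched since the restart. Hence $z$ is crystallized for the restarted process too, and that process realizes $E_k(0,2\ell^3)$. Summing over $j$ proves (7.1).

The cube $Q_{k+1}(0)$ is a disjoint union of $\ell^d$ cubes $Q_k(z)$. If it is bad at time $t$, more than $(\epsilon_{k+1}-\epsilon_k)\ell^d\ge\ell$ of these are bad. Three of them have corners $z$ at mutual sup-distance greater than $30\ell$.

If also $u_t(0)\le2\ell^6$, then (3.2) gives $u_t(z)\le\ell^7$ throughout $Q_{k+1}(0)$, outside an event of probability $e^{-\ell^2}$. By Lemma 3.1 and (7.1),
$$p_{k+1}\le e^{-\ell^2}+\ell^{3d}\big(2\ell^{4-\alpha}\big)^3=e^{-\ell^2}+8\ell^{-2\alpha-1}\le\ell_{k+1}^{-\alpha}.\qquad∎$$

**The density of activity.** Fix $t$, and choose $k$ with $\ell_k^3\ge t$, so that $u_t(0)\le\ell_k^3$. Switch off the clocks outside a large box. Given $\eta_0$, this yields a law that is fair in $B_{10\ell_k}$. On any bounded space-time region, it agrees with the infinite-volume process with probability tending to $1$ as the box grows. Thus $\mathbb P_\rho(Q_k(0)\text{ is bad at time }t)\le p_k$. By translation invariance,
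$$\mathbb P_\rho(0\text{ is crystallized at time }t)\le\epsilon_k+p_k\le3/L\le1/4 .$$

If $\eta_t$ is a checkerboard on $B_{2L}$ and $0$ is not crystallized, then $\eta_0$ differs from a checkerboard at fewer than $\sqrt L$ sites of $B_L$. The box $B_L$ contains $L$ disjoint edges. Each of them initially matches a given checkerboard with probability $\rho(1-\rho)\le1/4$, independently. So for large $L$ this event has probability at most $1/4$, whatever $\rho$ is.

Consequently, with probability at least $1/2$, some edge of $B_{2L}$ has equal occupation numbers at its endpoints at time $t$. By symmetry,
$$\frac1{2d|B_{2L}|}\le\mathbb P_\rho\big(\eta_t(0)=\eta_t(e_1)\big)=1-2\rho+2\,\mathbb P_\rho\big(\eta_t(0)=\eta_t(e_1)=1\big).$$
This is the inequality in (b), with $\varepsilon_d=1/(4d|B_{2L}|)$.

**No site fixates.** Let $\frac12-\varepsilon_d<\rho<1$. Then $\mathbb E_\rho u_t(0)/t$ is bounded away from $0$. Since $u_t(0)\le t$, it follows that $u_\infty(0)=\infty$ with positive probability. By ergodicity, almost surely some site has infinite odometer. By (3.2) at arbitrarily large scales, all sites do.

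Suppose $x$ is touched only finitely often. Since $u_\infty(x)=\infty$, it is eventually occupied. If a neighbour of $x$ were touched infinitely often, then at arbitrarily late times $x$ would have both an occupied and an empty neighbour. From such a configuration, the particle at $x$ jumps with probability at least $c$. By Lévy's zero–one law, $x$ would then be touched infinitely often, a contradiction.

So almost surely the set of sites touched finitely often is either empty or all of $\mathbb Z^d$. In the second case $\eta_t(0)\to1$. That case has probability $0$ or $1$ by ergodicity, and probability $1$ would contradict $\mathbb E_\rho\eta_t(0)=\rho<1$. This completes the proof of the theorem. ∎
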